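\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,microtype,mathpazo,cite}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\reals{{\mathbb R}}
\def\eps{{\varepsilon}}
\def\bd{{\partial}}
\def\cl#1{\overline{#1}}
\def\G{\mathcal{G}}

\begin{document}

\title{Nearly-Optimal Motion Planning\\ with Any Fixed Number of Degrees of Freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The general motion-planning problem, or piano movers' problem, asks for a path between two points of a $d$-dimensional configuration space that avoids $n$ semi-algebraic obstacles of constant complexity. For $d\ge4$, the best known bound has been the $O(n^d\log n)$ running time of Canny's roadmap algorithm, even though the reachable cell of the free space has complexity only $O(n^{d-1+\eps})$. In this paper we close this gap. For all fixed $d\ge2$ and $\eps>0$, we solve the problem deterministically in $O(n^{d-1+\eps})$ time, with no general-position assumption. The exponent is optimal, since a path may need $\Omega(n^{d-1})$ pieces. In particular, the motion of a rigid body of constant complexity in $\reals^3$ can be planned in $O(n^{5+\eps})$ time. For smooth obstacles in general position, we also construct all the faces of a single cell in $O(n^{d-1+\eps})$ time.
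\end{abstract}

%--------------------------------------------------------
\section{Introduction}
\label{sec:intro}

Let $M$ be the configuration space of a mechanical system with $d\ge2$ degrees of freedom, and let $O_1,\ldots,O_n\subseteq M$ be semi-algebraic sets\footnote{%
A set is semi-algebraic if it is described by a Boolean combination of finitely many polynomial inequalities. Its complexity is at most $b$ if it has such a description with at most $b$ polynomials of degree at most $b$. The complexity of a function is that of its graph. See~\cite{BPR,BCR}.}
of constant complexity, called \emph{obstacles}. Typically, $O_i$ consists of the placements at which one feature of the system collides with one feature of its environment. The \emph{free space} is $F=M\setminus\bigcup_iO_i$. Given $s,t\in F$, the \emph{motion-planning problem} is to decide whether $s$ and $t$ lie in the same connected component of $F$ and, if so, to produce a path in $F$ between them; see~\cite{HSS} for a survey. We take $M$ to be a fixed compact smooth semi-algebraic $d$-manifold without boundary, embedded in some $\reals^N$. Spaces such as $\reals^d$ and the group of rigid motions arise from such a manifold by deleting a set of constant complexity, which we count as one more obstacle.

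The free space can have $\Theta(n^d)$ vertices, but only the component $C$ that contains $s$ matters. This \emph{single cell} is known to have complexity $O^*(n^{d-1})$, where the $O^*(\cdot)$ notation hides a factor $n^\eps$, for an arbitrarily small prescribed $\eps>0$, and a constant that depends on $\eps$. A basic question is whether motion planning can be done within the same bound. The difficulty is that membership in $C$ is a global property: whether a free point can be reached may depend on obstacles far away from it. The question was answered for $d=2$ in 1989 and for $d=3$ in 1997. In this paper we answer it in the affirmative for every $d$.

\paragraph{Related work.}
Schwartz and Sharir~\cite{SS83} solved the general problem in $n^{2^{O(d)}}$ time, using cylindrical algebraic decomposition. Canny's roadmap algorithm~\cite{Ca88,Ca93} reduced the time to $O(n^d\log n)$, for fixed $d$ and $M=\reals^d$. Basu, Pollack, and Roy~\cite{BPR00} construct a roadmap on any $d$-dimensional variety in $O(n^{d+1})$ time. To our knowledge, no algorithm with an exponent smaller than $d$ was known for the general problem for any $d\ge4$.

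On the combinatorial side, Aronov and Sharir~\cite{AS94} proved that a single cell in an arrangement of simplices has complexity $O(n^{d-1}\log n)$. For surface patches of constant complexity, the bound $O^*(n^{d-1})$ is due to Guibas, Sharir, and Sifrony~\cite{GSS} for $d=2$, to Halperin and Sharir~\cite{HS95} for $d=3$, and to Basu~\cite{Ba03} for all $d$. Matching algorithms were given in~\cite{GSS} for $d=2$, and by Schwarzkopf and Sharir~\cite{SS97}, with randomization, for $d=3$. In higher dimensions, comparable bounds were known for particular systems. For example, Koltun~\cite{Ko05} plans the motion of a segment in $\reals^3$, where $d=5$, in $O^*(n^4)$ time, which nearly matches a lower bound of Ke and O'Rourke~\cite{KO}. For a segment in the plane, where $d=3$, Fischer~\cite{Fi26} recently proved a conditional near-quadratic lower bound for the decision problem.

The algorithm of~\cite{SS97} rests on a near-quadratic bound for the vertical decomposition of the cell, combined with lazy randomized incremental construction~\cite{BDS}. Agarwal, Ezra, and Sharir~\cite{AES} extended this approach to the complement of a union in $\reals^3$ and to the region below a lower envelope in $\reals^4$. For an arbitrary cell in dimension $d\ge4$, the available bound on the vertical decomposition is the bound $O^*(n^{2d-4})$ for the entire arrangement~\cite{CEGS,Ko04}, so this route does not improve on Canny's algorithm.

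\paragraph{Our contributions.}
Our approach resembles the one by which Agarwal, Ezra, and Sharir~\cite{AES} pass from three dimensions to four. They fix one or two surfaces and obtain many lower-dimensional instances, none of which obeys a good bound by itself. They then bound the \emph{total} size of these instances by a charging scheme in which a single random sample of the input serves all of them. We bound a similar total, the running time of an algorithm. Fixing $d-2$ obstacle boundaries gives $O(n^{d-2})$ two-dimensional \emph{slices}. Exploring $C$ within one slice may take quadratic time, but we show that the average cost per slice is nearly linear. The cell itself is never decomposed.

\smallskip
\noindent\textbf{\textit{Shallow vertices}} (Section~\ref{sec:shallow}).
We prove that only $O(k^{1-\eps}n^{d-1+\eps})$ vertices of the arrangement can be reached from $s$ along a path that meets at most $k$ obstacles. The path may cross the obstacles that define the vertex, and the algorithm needs this freedom. The proof is a variant of the charging schemes of~\cite{Sh94,HS95,Ba03}, and it does not assume the single-cell bound.

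\smallskip
\noindent\textbf{\textit{Algorithms}} (Sections~\ref{sec:regular} and~\ref{sec:general}).
Our algorithms are deterministic and run on the real RAM. Constants may depend on $M$, on $\eps$, and on the complexity of the obstacles. An \emph{arc} is the image of an injective continuous semi-algebraic map $[0,1]\to M$ of constant complexity, and a path is reported as a sequence of arcs.

\smallskip
\textit{Motion planning} (Theorem~\ref{thm:main}).
We solve the motion-planning problem in $O^*(n^{d-1})$ time. The obstacles may be open, closed, or neither, and may be in degenerate position. For a rigid body of constant complexity amid $n$ obstacles in $\reals^3$, this lowers the exponent from $6$ to $5$ (Corollary~\ref{cor:piano}).

\smallskip
\textit{Constructing a single cell} (Theorem~\ref{thm:faces}).
For smooth obstacles in general position, we compute the faces of $C$ of all dimensions, and their incidences, in $O^*(n^{d-1})$ time.

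\smallskip
Several ingredients of the algorithms have earlier sources. Agarwal, Aronov, and Sharir~\cite{AAS} used two-dimensional slices to compute the vertices, edges, and $2$-faces of a lower envelope, where membership can be tested one surface at a time. Within a slice we use Chazelle's hierarchical cuttings, with his distinction between rich and poor cells~\cite{Ch93}; see also~\cite{dBS}. Building a planar structure only where a search enters it is an idea used by Har-Peled~\cite{HP}. Linking curves and symbolic perturbations are standard in roadmap algorithms~\cite{Ca93,BPR}.

\smallskip
\noindent\textbf{\textit{Lower bound}} (Section~\ref{subsec:lower}).
A simple maze in $\reals^d$ forces every path to have $\Omega(n^{d-1})$ arcs. The exponent $d-1$ is thus optimal for algorithms that report a path.

%--------------------------------------------------------
\section{Shallow vertices around a single cell}
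\label{sec:shallow}

Put $S=\{1,\ldots,n\}$, and abbreviate $T\cup\{i\}$ and $T\setminus\{i\}$ as $T+i$ and $T-i$. In this section and the next one, we assume that the obstacles are \emph{regular}. This means that
\[
O_i=\{x\in M\mid g_i(x)>0\},
\]
where $g_i$ is a semi-algebraic $C^3$ function on $M$ of constant complexity, and that at each point of $M$ the differentials of those $g_i$ that vanish there are linearly independent. The assumption is removed in Section~\ref{sec:general}. For $T\subseteq S$, let
\[
X_T=\{x\in M\mid g_i(x)=0\text{ for all }i\in T\},\qquad F_T=X_T\cap F .
\]
In particular, $X_\emptyset=M$. Regularity has two immediate consequences.
\begin{itemize}
\item[(G1)] $X_T$ is either empty or a compact manifold of dimension $d-|T|$ without boundary. It is empty when $|T|>d$, and has $O(1)$ points when $|T|=d$.
\item[(G2)] If $i\notin T$ and $x\in X_{T+i}$, then every neighborhood of $x$ in $X_T$ meets $O_i$.
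\end{itemize}
A \emph{vertex} is a point of some $X_D$ with $|D|=d$. By (G1), it determines $D$. For $R\subseteq S$, let $C(R)$ be the component of $M\setminus\bigcup_{i\in R}O_i$ that contains $s$. Thus $C=C(S)$, and $C(R')\supseteq C(R)$ whenever $R'\subseteq R$. The \emph{depth} of a point is the smallest number of obstacles met by a path from $s$ to that point. The goal of this section is the following bound.

\begin{theorem}
\label{thm:shallow}
Let $O_1,\ldots,O_n$ be regular obstacles, let $s\in F$, and let $0<\eps<1$. For every $k\ge1$, the number of vertices of depth at most $k$ is $O(k^{1-\eps}n^{d-1+\eps})$.
\end{theorem}

This does not follow directly from the single-cell bound by random sampling. The obstacles that define a vertex may themselves separate it from $s$, and they cannot be left out of the sample. We first bound the number of vertices that are local maxima of a cell (Section~\ref{subsec:peaks}), and then charge all the others (Section~\ref{subsec:charging}).

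\subsection{Local maxima of a single cell}
\label{subsec:peaks}

Fix a generic linear function $h$ on $\reals^N$, which we call the \emph{height}. By Sard's theorem, $h$ has finitely many critical points on each $X_T$ with $|T|<d$. These form a set of constant complexity, so there are $O(1)$ of them for each $T$. Genericity also ensures that no vertex is such a critical point, and that distinct vertices have distinct heights.

Near a vertex $v\in X_D$, the functions $y_i=-g_i$, for $i\in D$, are local coordinates, and every derivative $\bd h/\bd y_i$ is nonzero at $v$. We call $v$ a \emph{peak} of $C(R)$ if $D\subseteq R$, $v\in C(R)$, and all these derivatives are negative. A peak is a strict local maximum of $h$ on $C(R)$. If instead $\bd h/\bd y_i>0$ at $v$, then the curve $X_{D-i}$ enters $O_i$ as we follow it downwards from $v$. Bounds like the next one also appear in~\cite{HS95,Ba03}.

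\begin{lemma}
\label{lem:peaks}
For $R\subseteq S$ of size $m\ge1$, the cell $C(R)$ has $O(m^{d-1})$ peaks.
\end{lemma}

\begin{proof}
Let $Z$ be the set of critical points of $h$ on the manifolds $X_T$ with $T\subseteq R$ and $|T|<d$. Then $|Z|=O(m^{d-1})$. Call a point of $C(R)$ \emph{ordinary} if it is neither a peak nor in $Z$. We claim:
\begin{itemize}
\item[($*$)] An ordinary point $x$ has a neighborhood $U$ such that $C(R)\cap U\cap\{h>h(x)\}$ is connected and has $x$ in its closure.
\end{itemize}
Indeed, let $T=\{i\in R\mid g_i(x)=0\}$, so that $C(R)$ is given near $x$ by the inequalities $y_i\ge0$, $i\in T$. If $|T|<d$, then $h$ and these $y_i$ extend to local coordinates, and any small coordinate box will do. If $|T|=d$, choose $i$ with $\bd h/\bd y_i>0$, and replace the coordinate $y_i$ by $h$. In the new coordinates $y_i$ increases with $h$. Take a small box $U$ whose highest cross-sections lie in $\{y_i>0\}$. Every point of $C(R)\cap U$ can be moved up, within $C(R)$, to such a cross-section, and this cross-section meets $C(R)$ in a convex set. This proves~($*$).

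At most one peak is a highest point of $C(R)$. Let $v$ be any other peak. For $c\le h(v)$, let $K(c)$ be the component of $C(R)\cap\{h\ge c\}$ that contains $v$. Let $c^*$ be the supremum of the values $c$ for which $K(c)$ has a point higher than $v$. A highest point of $K(c)$ is a local maximum of $h$ on $C(R)$, so it is one of the finitely many non-ordinary points. Hence one point $u$, higher than $v$, lies in $K(c)$ for all $c<c^*$. A nested intersection of compact connected sets is connected, so $u\in K(c^*)$. Since $K(h(v))=\{v\}$, we have $c^*<h(v)$.

Let $K_v$ be the component of $C(R)\cap\{h>c^*\}$ that contains $v$. It has no point higher than $v$, because a path from $v$ to such a point would stay at height at least $c$, for some $c>c^*$. In particular, $K_v$ determines $v$, and $u$ lies in another component. By ($*$), the connected set $K(c^*)$ is a union of closures of components of $C(R)\cap\{h>c^*\}$ and of finitely many points. Therefore $\cl{K_v}$ meets the closure of another component, at some point $z$ of height $c^*$. This point is not a peak, and by ($*$) it is not ordinary. So $z\in Z$, and we charge $v$ to $z$.

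A small ball about $z$ meets at most $d$ obstacles of $R$. The part of $C(R)\cap\{h>h(z)\}$ in this ball thus has constant complexity, and hence $O(1)$ components. It meets $K_v$ for every $v$ charged to $z$, so $z$ is charged $O(1)$ times.
\end{proof}

\subsection{The charging scheme}
\label{subsec:charging}

Let $D\subseteq R\subseteq S$, with $|D|=d$. A pair $(v,E)$, where $v\in X_D$ and $E\subseteq D$, is \emph{accessible} in $R$ if $v\in C(R\setminus E)$. The \emph{rank} of $D$ in $R$ is the number of its accessible pairs. It is bounded by a constant $J$, and deleting elements of $R\setminus D$ keeps every accessible pair accessible.

Let $\varphi_j(R)$ be the number of sets $D\subseteq R$ of rank at least $j$, and put $\varphi_j(m)=\max_{|R|\le m}\varphi_j(R)$. Note that $\varphi_{J+1}=0$. Let $\varphi_j^{\le k}(R)$ be the number of sets $D\subseteq R$ that have rank at least $j$ in $R\setminus K$, for some $K\subseteq R\setminus D$ of size at most $k$.

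Fix $R$ of size $m$, an integer $2\le k\le m/(4d)$, and $1\le j\le J$. A random subset of $R$ of size $\lfloor m/k\rfloor$ contains a given $D$ and avoids the corresponding $K$ with probability $\Omega(k^{-d})$. As in Clarkson and Shor~\cite{CS}, this gives
\begin{equation}
\label{eq:CS}
\varphi_j^{\le k}(R)=O\bigl(k^d\varphi_j(m/k)\bigr).
\end{equation}

\paragraph{Preliminary step.}
For each $D$ of rank at least $j$ in $R$, choose an accessible pair $(v,E)$ with $|E|$ minimum and, subject to this, with $v$ lowest. If $E=\emptyset$ and $v$ is a peak, we discard $D$. Otherwise we choose $i\in D$ as follows. If $E\ne\emptyset$, we take any $i\in E$. If $E=\emptyset$, we take $i$ so that $X_{D-i}$ enters $O_i$ just below $v$.

Put $T=D-i$ and $E_0=E-i$. The critical points of $h$ cut the curve $X_T$ into $O(1)$ open pieces, on each of which $h$ is strictly monotone. Let $\alpha$ be the piece containing $v$. We group the sets $D$ according to the triple $(T,E_0,\alpha)$. There are $O(m^{d-1})$ groups, and from each group we discard the member whose chosen vertex is lowest. By Lemma~\ref{lem:peaks}, we have discarded $O(m^{d-1})$ sets in all.

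For a remaining set $D=T+i$, let $T+i'$ be the next lower member of its group, and let $w$ be the vertex chosen for that member. Then
\begin{equation}
\label{eq:w}
w\in C\bigl(R\setminus(E_0+i')\bigr).
\end{equation}
Let $[w,v]$ denote the part of $\alpha$ from $w$ to $v$, and let $K$ be the set of all $l\in R\setminus D$ such that $g_l\ge0$ somewhere on $[w,v]$. Note that $i'\in K$. We call $D$ \emph{light} if $|K|\le k$, and \emph{heavy} otherwise.

\paragraph{Light sets.}
Put $R'=R\setminus K$. By~(\ref{eq:w}), $w\in C(R'\setminus E_0)$, and in particular $g_i(w)\le0$. Follow $[w,v]$ upwards from $w$ to the first point $v'$ at which $g_i$ vanishes. Then $v'\in X_D$. The traversed portion avoids $O_i$, the obstacles of $T$, and the obstacles of $R'\setminus D$. Hence $(v',E_0)$ is accessible in $R'$.

This pair is not accessible in $R$. If $E\ne\emptyset$, this is because $|E_0|<|E|$. If $E=\emptyset$, then $g_i$ is positive just below $v$, so $v'$ is strictly lower than $v$, and the claim follows from the choice of $v$. Thus $D$ has rank at least $j+1$ in $R'$, and there are at most $\varphi_{j+1}^{\le k}(R)$ light sets.

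\paragraph{Heavy sets.}
We have $g_l(v)<0$ for every $l\in R\setminus D$. Follow $[w,v]$ downwards from $v$, and for $l\in K$ let $u_l$ be the first point at which $g_l$ vanishes. By (G1), these points are distinct vertices. Let $K_0\subseteq K$ index the first $k$ of them, and charge $D$ to these $k$ vertices.

For $l\in K_0$, the walk from $v$ to $u_l$ shows that $u_l\in C(R\setminus(D\cup K_0))$. So the pair $(u_l,T+l)$ becomes accessible when the $k$ elements of $K_0+i-l$ are deleted, and $T+l$ is counted in $\varphi_1^{\le k}(R)$. The half-open intervals $[w,v)$ of one group are pairwise disjoint, and a vertex lies on the pieces $\alpha$ of at most $d2^{d-1}$ groups. Hence each vertex is charged $O(1)$ times, and there are $O(\varphi_1^{\le k}(R)/k)$ heavy sets.

\paragraph{Solving the recurrence.}
Adding the three contributions and using~(\ref{eq:CS}), we obtain
\begin{equation}
\label{eq:rec}
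\varphi_j(R)\le c\Bigl(m^{d-1}+k^{d-1}\varphi_1(m/k)+k^d\varphi_{j+1}(m/k)\Bigr),
\end{equation}
where $c\ge1$ does not depend on $k$. As in~\cite{Sh94}, we use a different value of $k$ for each $j$. Put $b_1=1$. For $j=1,\ldots,J$, choose an integer $k_j\ge2$ with $ck_j^{-\eps}\le b_j/3$, and put $b_{j+1}=b_j/(3ck_j)$. We claim that
\[
\varphi_j(m)\le b_jB\,m^{d-1+\eps}\qquad\text{for all $j$ and $m$,}
\]
where $B\ge3c/b_J$ is large enough for this to hold when $m<4d\max_jk_j$. For larger $m$, induction and~(\ref{eq:rec}), with $k=k_j$, give
\[
\varphi_j(R)\le m^{d-1+\eps}\bigl(c+cBk_j^{-\eps}+ck_jb_{j+1}B\bigr)\le b_jB\,m^{d-1+\eps}.
\]

Finally, suppose that a path from $s$ to a vertex $v\in X_D$ meets at most $k$ obstacles. Deleting those that are not in $D$ makes $(v,D)$ accessible. For $2\le k\le n/(4d)$, the number of such vertices is therefore
\[
O\bigl(\varphi_1^{\le k}(S)\bigr)=O\bigl(k^d(n/k)^{d-1+\eps}\bigr)=O(k^{1-\eps}n^{d-1+\eps}).
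\]
For larger $k$ the trivial bound $O(n^d)$ suffices, and the case $k=1$ follows from the case $k=2$. This proves Theorem~\ref{thm:shallow}. \hfill$\Box$

%--------------------------------------------------------
\section{Motion planning amid regular obstacles}
\label{sec:regular}

In this section we present the algorithm for regular obstacles. We reduce the connectivity of $F$ to that of its two-dimensional faces and of some auxiliary arcs (Section~\ref{subsec:slices}), define a hierarchy of cuttings on each slice (Section~\ref{subsec:cuttings}), and build only those parts of the hierarchies that meet $C$ (Section~\ref{subsec:search}).

For later use, we keep track of how the algorithm accesses its input. Call a point, set, or map \emph{simple} if it is defined by a first-order formula over the reals, taken from a fixed finite list, whose parameters are $s$, $t$, and the coefficients of $O(1)$ obstacles. A \emph{test} evaluates a sentence of the same kind, which takes $O(1)$ time by quantifier elimination. An algorithm is \emph{local} if it stores only simple objects, each as a formula with a list of indices, and examines the real input only through tests.

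By Hardt's triviality theorem, the triangulation theorem, and semi-algebraic choice~\cite{BPR,BCR}, the following objects can be chosen to be simple, after enlarging the list of formulas: the components of a simple set, a point in each of them, a triangulation of a compact simple set with $O(1)$ simplices, and a path of $O(1)$ arcs between two simple points of a connected simple set. We nest these operations only to bounded depth.

\subsection{Reduction to two-dimensional slices}
\label{subsec:slices}

The \emph{slices} are the surfaces $X_T$ with $|T|=d-2$. For each $T$ with $|T|\le d-2$, we fix a triangulation of $X_T$ and an order of its vertices. We also define a finite set $P_T\subseteq F_T$ of \emph{terminals}, by increasing size of $T$, starting with $P_\emptyset=\{s,t\}$.

Suppose that $|T|\le d-3$ and that $P_T$ is known. The \emph{seeds} of $T$ are the points of $P_T$, together with one point from each component of $X_T\cap\{g_i\ge0\}$, for every $i\notin T$. If a seed lies in the relative interior of a simplex of dimension at least $2$, its \emph{spoke} is the arc that corresponds to the straight segment from the seed to the first vertex of that simplex. Two spokes either are nested or share at most a vertex of the triangulation. We keep one copy of each maximal spoke. Let $\Gamma_T\subseteq X_T$ be the graph formed by these spokes and by the edges of the triangulation. It contains all the seeds.

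For each arc $\alpha$ of $\Gamma_T$ and each $i\notin T$, the set $\alpha\cap X_{T+i}$ has $O(1)$ components, each a closed subarc or a point. (A point counts as its own endpoint.) The graph $\Gamma_T$ \emph{contributes} to $P_{T+i}$ those endpoints of these components that lie in $F$.

Each set $P_T$ receives contributions from at most $d$ graphs. By induction on $|T|$, it has $O(n)$ points, and $\Gamma_T$ has $O(n)$ arcs. We call the components of $\Gamma_T\cap F$ the \emph{tracks} of $T$. To compute them, we sort the terminals of $T$ and the $O(n)$ endpoints above along each arc, and then scan the arc, maintaining the number of obstacles that contain the current point. This takes $O(n^2\log n)$ time for each $T$, and $O(n^{d-1}\log n)$ time in all.

\begin{lemma}
\label{lem:holes}
Let $|T|\le d-3$, and put $B_T=\bigcup_{i\notin T}F_{T+i}$. For each component $K$ of $F_T$, the set $K\cap(\Gamma_T\cup B_T)$ is nonempty and connected.
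\end{lemma}

\begin{proof}
Write $X=X_T$, let $Y$ be the $1$-skeleton of its triangulation, and put
\[
A=\Gamma_T\cup\bigcup_{i\notin T}\bigl(X\cap\{g_i\ge0\}\bigr).
\]
By the choice of the seeds, every component of $A$ meets $Y$, so $H_0(A,Y)=0$. We also have $H_1(X,Y)=0$. The exact homology sequence
\[
H_1(X,Y)\longrightarrow H_1(X,A)\longrightarrow H_0(A,Y)
\]
shows that $H_1(X,A)=0$. Moreover, $H_0(X,A)=0$, since $A$ meets every component of $X$.

The compact semi-algebraic sets $F_T$ and $A$ cover $X$, and they are subcomplexes of some triangulation of $X$. By excision, $H_q(F_T,F_T\cap A)=0$ for $q=0,1$. The inclusion of $F_T\cap A$ in $F_T$ is therefore a bijection on components. It remains to note that $F_T\cap A=(\Gamma_T\cap F)\cup B_T$.
\end{proof}

A \emph{piece} with \emph{label} $T$ is a track of $T$ if $|T|\le d-3$, and a component of $F_T$ if $|T|=d-2$. We call pieces of the second kind \emph{$2$-faces}. Every terminal in $P_T$ lies in a piece with label $T$. Let $\G$ be the graph whose nodes are the pieces, with the following links.
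\begin{itemize}
\item[(L1)] If $\Gamma_T$ contributes $p$ to $P_{T+i}$, we link the two pieces with labels $T$ and $T+i$ that contain $p$.
\item[(L2)] We link two $2$-faces, with labels $T$ and $T'$, if $|T\cup T'|=d-1$ and they intersect.
\end{itemize}

\begin{lemma}
\label{lem:graph}
Let $|T|\le d-2$, and let $K$ be a component of $F_T$. The pieces that lie in $K$ and whose labels contain $T$ induce a nonempty connected subgraph $\G(T,K)$ of $\G$.
\end{lemma}

\begin{proof}
We use downward induction on $|T|$. For $|T|=d-2$ the subgraph is a single node, so let $|T|\le d-3$.

Suppose that a component $K'$ of $F_{T+i}$ meets a component $K''$ of $F_{T+j}$, where $i,j\notin T$ are distinct. If $|T|=d-3$, they are linked by (L2). Otherwise they contain a common component of $F_{T+i+j}$, whose nonempty subgraph is part of both $\G(T+i,K')$ and $\G(T+j,K'')$. Hence, for each component $B$ of $B_T$, the subgraphs $\G(T+i,K')$ with $K'\subseteq B$ together induce a connected subgraph $\G_B$.

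Next, suppose that a track $\tau$ of $T$ meets $B$ at a point $x$ of an arc $\alpha$ of $\Gamma_T$. Let $p$ be an endpoint of the component of $\alpha\cap B_T$ that contains $x$. Then $p\in\tau\cap B$. We claim that $p$ is an endpoint of a component of $\alpha\cap X_{T+i}$, for some $i\notin T$. Otherwise $p$ is interior to $\alpha$, and every $g_i$ that vanishes at $p$ vanishes on a neighborhood of $p$ in $\alpha$. The other functions are negative near $p$, so a neighborhood of $p$ in $\alpha$ lies in $B_T$, a contradiction. Thus $p$ gives a link of type (L1) between $\tau$ and $\G_B$.

Every node of $\G(T,K)$ is a track of $T$ or belongs to some $\G_B$ with $B\subseteq K$. These tracks and these sets $B$ are finitely many compact sets, and by Lemma~\ref{lem:holes} their union is nonempty and connected. So their intersection graph is connected, and the lemma follows.
\end{proof}

Linked pieces intersect. Taking $T=\emptyset$, we conclude that the pieces contained in $C$ form one component of $\G$. We cannot afford to compute all of $\G$, which may have $\Theta(n^d)$ nodes, and we turn to exploring just this component.

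\subsection{Hierarchical cuttings of a slice}
\label{subsec:cuttings}

Fix a slice $X_T$, and identify each triangle of its triangulation with a triangle in the plane. There $X_{T+i}$, for $i\notin T$, becomes a compact semi-algebraic set $\gamma_i$ of dimension at most $1$ and of constant complexity, which we call a \emph{curve}. Two curves meet only at vertices, and no three have a common point. We split each curve into $O(1)$ points, vertical segments, and graphs of continuous functions.

A \emph{trapezoid} is an open set $\{(x,y)\mid a<x<a',\ f(x)<y<f'(x)\}$ in one of the triangles. Its floor $f$ and its ceiling $f'>f$ each lie on one of these graphs or on a side of the triangle, and each of $a,a'$ is determined by at most two curves or sides. Consider the planar vertical decomposition of a trapezoid $\Delta$ by a set $R$ of curves. Each wall is either inherited from $\Delta$ or erected at a point determined by at most two curves or sides, so the cells are again trapezoids. Consequently, trapezoids remain simple however often they are refined. The number of cells is $O(1+|R|)$, plus $O(1)$ for each pair of curves of $R$ that meet in $\Delta$.

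The next lemma is the version for curves of the vertex-sensitive cuttings of~\cite{Ch93,dBS}. We include a proof because we need the construction to be local.

\begin{lemma}
\label{lem:cutting}
There is a constant $c_0$ such that the following holds for every constant $\rho\ge2$, with $r=\lceil c_0\rho\log\rho\rceil$. Let $\Delta$ be a trapezoid that is met by $m\ge1$ curves and contains $\chi$ vertices. Given these curves, a local algorithm can subdivide $\Delta$, in $O(m)$ time, into at most $c_0(r+r^2\chi/m^2)$ trapezoids, each met by at most $m/\rho$ curves.
\end{lemma}

\begin{proof}
Let $L$ be the set of curves that meet $\Delta$. If $m\le r$, we decompose $\Delta$ by all of $L$, so assume that $m>r$. Consider the range space on $L$ whose ranges are the sets $\{\gamma\in L\mid\gamma\cap Q\ne\emptyset\}$, where $Q$ is a planar semi-algebraic set of complexity at most $b$. We take the constant $b$ large enough to allow all trapezoids and all sets $\gamma\cap\Delta$. The VC-dimension is bounded independently of $\rho$.

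A \emph{$(1/r)$-approximation} is a subset $A\subseteq L$ such that each range contains the same fraction of $A$ as of $L$, up to an additive error of $1/r$. Matou\v{s}ek's algorithm~\cite{Ma95} computes one of constant size, deterministically and in $O(m)$ time, given an oracle that lists the ranges on any subset in polynomial time. Such an oracle is provided by a cylindrical algebraic decomposition of the parameter space of $Q$. Each sample point of that decomposition is defined by $O(1)$ curves, so the oracle is local.

The fraction of the pairs $(\gamma,\gamma')\in L\times L$ with $\gamma\cap\gamma'\cap\Delta\ne\emptyset$ is at most $(2\chi+m)/m^2$. Replacing $L$ by $A$ in one factor at a time, we see that the corresponding fraction in $A\times A$ is at most $2\chi/m^2+3/r$. Let $R$ consist of $r$ independent random draws from $A$. By Markov's inequality, with probability at least $1/2$ only $O(r+r^2\chi/m^2)$ pairs of $R$ meet in $\Delta$. By the $\eps$-net theorem~\cite{HW}, if $c_0$ is large then with probability greater than $1/2$ the set $R$ hits every range that contains more than $|A|/(2\rho)$ elements of $A$. In that case each trapezoid of the decomposition by $R$ is met by at most $|A|/(2\rho)$ curves of $A$.

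Both events hold for some $R$. In constant time we try all subsets of $A$, and keep the smallest decomposition whose trapezoids are each met by at most $|A|/(2\rho)$ curves of $A$. Each of them is met by at most $m/(2\rho)+m/r\le m/\rho$ curves of $L$.
\end{proof}

\paragraph{The tree of a slice.}
Given $0<\eps<1$, we choose $\rho\ge 2$ so large that
\begin{equation}
\label{eq:rho}
2c_0r\le\rho^{1+\eps}.
\end{equation}
Each node $\nu$ of the tree has an open region $\Delta_\nu\subseteq X_T$ and a \emph{conflict list} $L_\nu=\{i\in S\mid O_i\cap\Delta_\nu\ne\emptyset\}$. The region of the root is $X_T$, and it is subdivided into the open triangles. Any other node is a \emph{leaf} if its list is empty, and is otherwise subdivided by Lemma~\ref{lem:cutting}. The children of a node are the cells of its subdivision that are not contained in any single obstacle.

Since the obstacles are open, only those in $L_\nu$ meet the closure $\cl{\Delta_\nu}$. By (G2), if $X_{T+i}$ meets $\Delta_\nu$, for some $i\notin T$, then $i\in L_\nu$. The converse holds for every node other than the root, because its region is connected and is not contained in $O_i$. Below the triangles, the lists thus shrink by a factor of at least $\rho$ at each level. The tree has height $O(\log n)$, and each node has $O(1)$ children.

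\paragraph{Atoms, gates, and exits.}
The \emph{frame} $W_\nu$ of a leaf is $\cl{\Delta_\nu}$. The frame of any other node is the union of the boundaries of all the cells of its subdivision. The \emph{atoms} of $\nu$ are the components of $W_\nu\cap F$. A leaf has a single atom, its whole frame.

If $\nu$ is not a leaf, then $W_\nu$ is a graph with $O(1)$ edges. We cut each edge at the endpoints of the components of its intersection with $X_{T+i}$, for all $i\in L_\nu$, and call the nodes of the refined graph \emph{breakpoints}. There are $O(1+|L_\nu|)$ of them, and each $g_i$ with $i\in L_\nu$ has constant sign on each open edge of the refined graph. The atoms can thus be computed by sorting, in $O((1+|L_\nu|)\log n)$ time.

A \emph{gate} of a node $\nu$ other than the root is a component of $\bd\Delta_\nu\cap F$. It lies in one atom of $\nu$ and in one atom of the parent of $\nu$, and we say that it \emph{joins} these two atoms. An \emph{exit} of $\nu$ is a pair $(q,i)$, where $i\in L_\nu$ and $q$ is a breakpoint of $\nu$ that lies in $F_{T+i}$. A breakpoint gives rise to at most two exits.

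To \emph{locate} a point $x\in F_T$, we start at the root and, as long as $x$ is not in the frame of the current node, move to the child whose region contains it. We stop at a node $\nu$ with $x\in\Delta_\nu\cap W_\nu$. The atom of $\nu$ that contains $x$ is the \emph{home} of $x$ in this slice.

\begin{lemma}
\label{lem:atoms}
(i) The atoms of the tree cover $F_T$. Two atoms lie in the same $2$-face if and only if they are joined by a chain of gates.

\smallskip\noindent
(ii) For every $i\notin T$ and $x\in F_{T+i}$, there is an exit $(q,i)$ such that $q$ and $x$ lie in the same component of $F_{T+i}$. If $x$ is a vertex, we can take $q=x$.
\end{lemma}

\begin{proof}
(i) We prove, from the leaves up, the corresponding claim for the subtree of $\nu$ and the components of $\cl{\Delta_\nu}\cap F$. It is trivial for a leaf. Otherwise $\cl{\Delta_\nu}\cap F$ is the union of finitely many compact connected sets: the atoms of $\nu$, and the components of $\cl{\Delta_{\nu'}}\cap F$ for the children $\nu'$. Suppose that a component for $\nu'$ meets an atom of $\nu$, or a component for another child, at a point $x$. Then $x\in\bd\Delta_{\nu'}$. The gate containing $x$ joins an atom in this component to the atom of $\nu$ that contains $x$. So every intersection between these sets is accounted for by gates, and the claim follows by induction.

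(ii) Let $\nu$ be the node at which the location of $x$ stops. Since $x\in\Delta_\nu$, we have $i\in L_\nu$, so $\nu$ is not a leaf. If $x$ is a breakpoint, take $q=x$. Otherwise $x$ lies on an open edge of the refined graph. The signs are constant along this edge, so its closure lies in $F_{T+i}$, and we let $q$ be one of its endpoints. If $x$ is a vertex, then both of its defining indices outside $T$ are in $L_\nu$, and (G1) rules out the second case.
\end{proof}

\subsection{The search and its cost}
\label{subsec:search}

To \emph{open} a node is to compute its subdivision, atoms, and exits, and the lists and gates of its children, and to match its own gates with its atoms. The terminals of a slice are initially stored at its root. When a node is opened, each terminal stored there is attached to its home if it lies in the frame, and is passed to the appropriate child otherwise.

We compute all the tracks and open all the roots. We then run a graph search on the tracks and atoms. It starts from the track of $\emptyset$ that contains $s$ or, when $d=2$, from the home of $s$. The moves are as follows.
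\begin{itemize}
\item[(a)] From a track, follow each of its links of type (L1). If the link leads into a slice, locate its terminal there and move to its home.
\item[(b)] From an atom, cross each gate that joins it to another atom. For each terminal attached to the atom, move to the tracks that contributed it.
\item[(c)] From an atom of the slice $X_T$, for each exit $(q,i)$ of its node with $q$ in the atom, and for each $j\in T$, move to the home of $q$ in the slice $X_{T+i-j}$.
\end{itemize}
A node other than a root is opened only when the search first enters it, either through a gate or while locating a point.

Each move passes between two intersecting connected subsets of $F$, so the search stays in $C$. In particular,
\begin{equation}
\label{eq:opened}
\cl{\Delta_\nu}\cap C\ne\emptyset\quad\text{for every opened node $\nu$ other than a root.}
\end{equation}
Conversely, by Lemma~\ref{lem:atoms}(i), once the search reaches a $2$-face it visits all the atoms of that $2$-face. It therefore follows all links of type (L1) from the pieces it reaches. Suppose that two $2$-faces, with labels $T$ and $T+i-j$, intersect. They then share a component of $F_{T+i}$, and by Lemma~\ref{lem:atoms}(ii) a move of type (c) leads from the first to the second. So the links of type (L2) are followed too. By Lemma~\ref{lem:graph}, the search visits exactly the tracks and atoms that lie in $C$.

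\begin{lemma}
\label{lem:cost}
The sum of $|L_\nu|^{1+\eps}$, over the opened nodes of all the slices, is $O(n^{d-1+\eps}\log^2n)$.
\end{lemma}

\begin{proof}
Call $|L_\nu|^{1+\eps}$ the \emph{weight} of $\nu$. The roots and the triangles have total weight $O(n^{d-1+\eps})$. Let $\nu$ be an opened node that is neither a root nor a leaf, and let $\chi_\nu$ be the number of vertices in $\Delta_\nu$. Call $\nu$ \emph{poor} if $\chi_\nu\le|L_\nu|^2/r$, and \emph{rich} otherwise.

A poor node has at most $2c_0r$ children, each of weight at most $(|L_\nu|/\rho)^{1+\eps}$. By~(\ref{eq:rho}), their total weight does not exceed its own. The children of a rich node have total weight at most a constant times its own. Hence the weight of the opened nodes at any one level, over all slices, is $O(n^{d-1+\eps})$ plus a constant times the total weight of the rich nodes. There are $O(\log n)$ levels, so it suffices to bound the latter weight by $O(n^{d-1+\eps}\log n)$.

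Let $k$ be a power of $2$, and consider the rich nodes with $k/2<|L_\nu|\le k$. Each has weight $O(k^{\eps-1}\chi_\nu)$. By~(\ref{eq:opened}), a vertex in $\Delta_\nu$ can be reached from $s$ by moving first within $C$ and then within $\cl{\Delta_\nu}$. Such a path meets only obstacles of $L_\nu$, so the vertex has depth at most $k$. None of these nodes is an ancestor of another, since $\rho\ge2$, and so their regions within one slice are disjoint. A vertex lies in $\binom d2$ slices. By Theorem~\ref{thm:shallow}, the total weight of these nodes, over all slices, is
\[
O\bigl(k^{\eps-1}\cdot k^{1-\eps}n^{d-1+\eps}\bigr)=O(n^{d-1+\eps}).
\]
Summing over the $O(\log n)$ values of $k$ completes the proof.
\end{proof}

Apart from the handling of terminals, opening $\nu$ takes $O((1+|L_\nu|)\log n)$ time and creates $O(1+|L_\nu|)$ atoms, gates, and exits. Locating a point takes $O(\log n)$ time, not counting the nodes that it opens: constant time per level, and one binary search at the end. Each of the $O(n^{d-1})$ terminals costs $O(\log n)$ time in all. The total running time is thus $O(n^{d-1+\eps}\log^3n)$.

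We have $t\in C$ if and only if the search visits the track of $\emptyset$ that contains $t$ or, when $d=2$, the home of $t$. In that case the search tree gives a sequence of distinct tracks and atoms from $s$ to $t$, in which consecutive members share a known simple point. We connect these points along the edges of the tracks and frames, and by $O(1)$ arcs inside each leaf. All the steps are local, and we obtain:

\begin{theorem}
\label{thm:regular}
For $n$ regular obstacles, the motion-planning problem can be solved by a deterministic local algorithm in $O^*(n^{d-1})$ time. If a path exists, the algorithm returns one that consists of $O^*(n^{d-1})$ simple arcs.
\end{theorem}

\subsection{Constructing the entire cell}
\label{subsec:faces}

The \emph{faces} of $C$ are the components of the sets $F_T$, for $|T|\le d$, that lie in $C$. Their \emph{incidence graph} joins each such component of $F_{T+i}$ to the component of $F_T$ that contains it.

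The search finds all the pieces in $C$ and all the links between them. By Lemma~\ref{lem:graph}, for $|T|\le d-2$ the faces in $F_T$ correspond to the components of the subgraph induced by those of these pieces whose labels contain $T$. Each piece or link takes part in at most $2^d$ such subgraphs, so all these components can be found in $O^*(n^{d-1})$ time. Any one piece of a face identifies the faces that contain it.

By Lemma~\ref{lem:atoms}(ii), the visited exits include a point on each one-dimensional face. They also include each vertex of $C$, which appears as a breakpoint with two exits. We sort the visited exits along each curve $X_T$ with $|T|=d-1$. The portion of the curve between two consecutive exits contains no vertex of $C$ in its interior. It therefore lies in $C$ if and only if it is free near its first endpoint, which depends only on the at most $d$ functions vanishing there. This yields the remaining faces, and the atoms containing their exits identify the incident $2$-faces.

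\begin{theorem}
\label{thm:faces}
For $n$ regular obstacles and a point $s\in F$, the incidence graph of the faces of the cell containing $s$, with a point on each face, can be computed deterministically in $O^*(n^{d-1})$ time.
\end{theorem}

%--------------------------------------------------------
\section{Arbitrary obstacles, and a lower bound}
\label{sec:general}

We now remove the regularity assumption and obtain our main result.

\begin{theorem}
\label{thm:main}
Let $d\ge2$ and $\eps>0$ be constants, and let $M$ be $\reals^d$ or a fixed compact smooth semi-algebraic $d$-manifold without boundary. Given $n$ semi-algebraic obstacles of constant complexity in $M$ and two free points $s,t$, one can decide deterministically, in $O(n^{d-1+\eps})$ time, whether $s$ and $t$ lie in the same component of the free space. If they do, a free path between them can be computed within the same time bound.
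\end{theorem}

Stereographic projection reduces the case $M=\reals^d$ to that of a sphere, with the pole as an extra obstacle. So let $M$ be compact, and put $A_i=M\setminus O_i$. We first handle the case in which every $A_i$ is closed (Section~\ref{subsec:closed}), and then the general case (Section~\ref{subsec:arbitrary}). Since the algorithm is local, each of the two reductions costs only a constant factor.

\subsection{Open obstacles}
\label{subsec:closed}

Suppose that each $A_i$ is closed. By the finiteness theorem~\cite[Section~2.7]{BCR}, we can write $A_i=\bigcup_a\bigcap_b\{p_{iab}\ge0\}$, where the number and the degrees of the polynomials $p_{iab}$ are bounded. By semi-algebraic choice, their coefficients can be taken to be simple. The function
\[
f_i=\prod_a\sum_b\min\{p_{iab},0\}^4
\]
is nonnegative and of class $C^3$, and its zero set is $A_i$. For a vector $\eta=(\eta_1,\ldots,\eta_n)$ of positive numbers, consider the obstacles defined by $g_i=f_i-\eta_i$. Their free space $F^\eta$ contains $F$.

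We say that a semi-algebraic condition $\Phi(\eta)$ holds \emph{eventually} if
\[
\exists a_1>0\ \ \forall\eta_1\in(0,a_1)\ \cdots\ \exists a_n>0\ \ \forall\eta_n\in(0,a_n)\quad\Phi(\eta).
\]
A semi-algebraic subset of $\reals$ is a finite union of points and intervals. By induction on $n$, exactly one of $\Phi$ and its negation holds eventually. A finite conjunction of conditions that hold eventually also holds eventually, and a nonzero polynomial in $\eta$ is eventually nonzero.

By the semi-algebraic Sard theorem~\cite{BCR}, the critical values of each map $(f_i)_{i\in T}\colon M\to\reals^{T}$ lie in the zero set of a nonzero polynomial. So the perturbed obstacles are eventually regular. Moreover, the components of $F$ have pairwise disjoint open neighborhoods, and by compactness these cover $F^\eta$ once all the $\eta_i$ are small. So, eventually, $s$ and $t$ are connected in $F^\eta$ if and only if they are connected in $F$.

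We run the algorithm of Theorem~\ref{thm:regular}, and answer each test by its eventual truth value. A test involves only $O(1)$ of the $\eta_i$, and the quantifiers for the others can be dropped. Its eventual truth value is thus itself a test on the original input. There are finitely many possible tests. Hence, eventually, all of them take these truth values and the two properties of the preceding paragraph hold. Our run coincides with the run on any such $\eta$, so it gives the correct answer in $O^*(n^{d-1})$ time.

If the answer is positive, we obtain simple arcs $\alpha_l(\eta)\subseteq F^\eta$, with endpoints $x_{l-1}(\eta)$ and $x_l(\eta)$, that form a path from $s$ to $t$. We let $\eta_n\to0$, then $\eta_{n-1}\to0$, and so on. A one-parameter semi-algebraic family of nonempty compact subsets of $M$ has a Hausdorff limit, since the distance functions of its members are $1$-Lipschitz and converge pointwise. The limit is first-order definable, and it is connected if the members are. Only $O(1)$ of the $n$ limits affect $\alpha_l$. Its iterated limit is therefore a simple compact connected set $Y_l$. All the $f_i$ vanish on $Y_l$, so $Y_l\subseteq F$. We join the limits of $x_{l-1}$ and $x_l$ by $O(1)$ arcs within $Y_l$. This proves Theorem~\ref{thm:main} for open obstacles, by an algorithm that is again local.

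\subsection{General obstacles}
\label{subsec:arbitrary}

We replace each $A_i$ by a compact subset that is large enough to contain a solution. We use the {\L}ojasiewicz inequality with a uniform exponent, in the following form~\cite{BM}. Let $u$ and $v$ be continuous semi-algebraic functions on a compact semi-algebraic set $K$, such that $u$ vanishes wherever $v$ does. Then $|u|^\ell\le c|v|$ on $K$, for some $c>0$, where $\ell$ depends only on the ambient dimension and on the complexities of $K$, $u$, and $v$.

\begin{lemma}
\label{lem:exhaust}
For all constants $b,b'$, there is a first-order formula that assigns, to each semi-algebraic set $A\subseteq M$ of complexity at most $b$ and each $\delta>0$, a compact set $A(\delta)\subseteq A$ with the following property. Every compact semi-algebraic set $K\subseteq A$ of complexity at most $b'$ lies in $A(\delta)$ for all sufficiently small $\delta$.
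\end{lemma}

\begin{proof}
We use induction on an upper bound for $\dim A$, starting from $A=\emptyset$. Let $Z$ be the closure of $\cl A\setminus A$, and put $A'=A\cap Z$. For nonempty $A$, we have $\dim A'\le\dim Z<\dim A$. The set $K\cap Z$ is a compact subset of $A'$ of bounded complexity. By induction, applied with larger constants, it lies in $A'(\delta)$ for all small $\delta$.

Write $\varrho(x,Y)=\min\{1,\mathrm{dist}(x,Y)\}$, with $\varrho(x,\emptyset)=1$. On $K$, the function $\varrho(x,K\cap Z)$ vanishes wherever $\varrho(x,Z)$ does. Hence $\varrho(x,K\cap Z)^\ell\le c\,\varrho(x,Z)$ on $K$, where $\ell$ depends only on $b$, $b'$, and $N$. Define
\[
A(\delta)=\bigl\{x\in\cl A\ \bigm|\ \delta\,\varrho(x,A'(\delta))^\ell\le\varrho(x,Z)\bigr\}.
\]
This set is compact. Its points in $Z$ lie in $A'(\delta)\subseteq A$, and its other points lie in $\cl A\setminus Z\subseteq A$. It contains $K$ as soon as $\delta\le1/c$ and $K\cap Z\subseteq A'(\delta)$.
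\end{proof}

Suppose that $s$ and $t$ lie in the same component of $F$. For the analysis only, take a cylindrical algebraic decomposition of $\reals^N$ adapted to $M$ and to all the obstacles. Each of its cells has constant complexity, independently of $n$. There is a chain of cells in $F$, from $s$ to $t$, in which the union of any two consecutive cells is connected. Hence $s$ and $t$ are joined in $F$ by finitely many arcs, whose complexity is at most a constant $b'$.

Apply Lemma~\ref{lem:exhaust}, with this $b'$, to each $A_i$, and put $F(\delta)=\bigcap_iA_i(\delta)\subseteq F$. For small $\delta$, the set $F(\delta)$ contains $s$ and $t$, and it contains these arcs if they exist. Therefore $s$ and $t$ are connected in $F$ if and only if they are connected in $F(\delta)$ for all sufficiently small $\delta$.

We run the local algorithm of Section~\ref{subsec:closed} on the open obstacles $M\setminus A_i(\delta)$, preceded by the tests $s,t\in A_i(\delta)$, and answer each test by its truth value for all sufficiently small $\delta>0$. After quantifier elimination, a test depends on the signs of $O(1)$ polynomials in $\delta$ of constant degree. Cauchy's bound gives, in $O(1)$ time, a positive number below all the positive roots of those that are not identically zero. Let $\delta_0$ be the smallest of these numbers over the whole run. The run coincides with the run on every $\delta\in(0,\delta_0]$, so its answer is correct. If it returns a path, substituting $\delta_0$ for $\delta$ gives a path in $F(\delta_0)\subseteq F$. This proves Theorem~\ref{thm:main}. \hfill$\Box$

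\medskip
The space $\reals^3\times SO(3)$ of placements of a rigid body embeds in the compact $6$-manifold $\mathbb S^3\times SO(3)$. The placements at which a given part of the body meets a given part of the environment form one obstacle. We thus obtain:

\begin{corollary}
\label{cor:piano}
Let a rigid body in $\reals^3$ be a union of $m$ semi-algebraic sets of constant complexity, and let it translate and rotate amid $n$ such sets. In $O((mn)^{5+\eps})$ time, one can compute a collision-free motion between two given placements, or report that there is none.
\end{corollary}

\subsection{A lower bound}
\label{subsec:lower}

Ke and O'Rourke~\cite{KO} proved bounds of the following kind for a moving segment, where $d=3$ or $d=5$. With general obstacles, a short construction works in every dimension.

\begin{theorem}
\label{thm:lower}
For every fixed $d\ge2$ and all large $n$, there are at most $n$ obstacles of constant complexity in $\reals^d$, and two points in one component of their free space, such that every free path between these points consists of $\Omega(n^{d-1})$ arcs.
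\end{theorem}

\begin{proof}
Let $m$ be a positive even integer. We define non-self-intersecting polygonal paths $\Lambda_j\subset\reals^j$, starting with $\Lambda_1=[0,1]$. Suppose that $\Lambda_j$ runs from $a$ to $b$. Put $e_k=b$ for even $k$ and $e_k=a$ for odd $k$, and let
\[
\Lambda_{j+1}=\bigl(\Lambda_j\times\{0,1,\ldots,m\}\bigr)\cup\bigcup_{k=0}^{m-1}\bigl(\{e_k\}\times[k,k+1]\bigr).
\]
This path runs from $(a,0)$ to $(b,m)$. Its complement is the union of the sets $O\times\reals$, where $O$ ranges over the obstacles that form the complement of $\Lambda_j$, the set $\reals^j\times(\reals\setminus[0,m])$, and the $m$ sets $(\reals^j\setminus\{e_k\})\times(k,k+1)$. So $\Lambda_d$ is the free space of $O(m)$ obstacles of constant complexity, and we can take $m=\Theta(n)$.

A free path between the ends of $\Lambda_d$ covers $\Lambda_d$, which meets the hyperplane $x_1=1/2$ in exactly $(m+1)^{d-1}$ points. An arc contained in $\Lambda_d$ meets this hyperplane in a finite set of constant complexity, and thus in $O(1)$ points.
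\end{proof}

%--------------------------------------------------------
\section{Conclusion}

We have shown that a collision-free path for a system with $d$ degrees of freedom, amid $n$ semi-algebraic obstacles of constant complexity, can be computed in $O^*(n^{d-1})$ time, and that this exponent is optimal. For regular obstacles, the same time suffices to construct a single cell of the free space. The algorithm decomposes only two-dimensional slices, and one global bound on the number of shallow vertices controls the total work in all of them.

We end with three open problems.
\begin{itemize}
\item[(i)] Replace the factor $n^\eps$ in the running time by a polylogarithmic factor.
\item[(ii)] Preprocess the cell of $s$, in $O^*(n^{d-1})$ time, so that one can decide in polylogarithmic time whether a query point is reachable from $s$.
\item[(iii)] Theorem~\ref{thm:lower} concerns the size of the output. Determine whether, for $d\ge4$, the existence of a path can be decided in $O(n^{d-1-\delta})$ time for some $\delta>0$.
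\end{itemize}

\end{document}
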